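\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Vis}{\operatorname{Vis}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\tZ}{\tilde Z}
\newcommand{\vep}{\varepsilon}
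\newcommand{\del}{\partial}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title[Isoresonant finiteness in every dimension]{Isoresonant Finiteness for Convex Co-compact Hyperbolic Manifolds of Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension, only finitely many convex co-compact hyperbolic manifolds share a given resonance set. Neither the topology nor the ends are prescribed. The main step shows that a convex core with many branch points forces either a very negative Euler characteristic or exponential decay of a Selberg zeta function on a real interval.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A hyperbolic manifold of infinite volume is not determined by its resonances. Isoresonant pairs were found by Guillop\'e--Zworski \cite[Remark 2.15]{GZ97} for surfaces and by Brooks--Gornet--Perry \cite{BGP} in dimension three. What one can hope for is finiteness. This was proved by McKean \cite{McK} for closed hyperbolic surfaces, by M\"uller \cite{Mu} for finite area, and by Borthwick--Judge--Perry \cite{BJP} for infinite area. In dimension three, Courtois--Kim \cite{CK} showed that the length spectrum leaves finitely many convex co-compact manifolds in a given homotopy type without handlebody factor. For variable negative curvature, Borthwick--Perry \cite{BP} obtained finiteness of topological types in dimensions four and higher. There the manifold is prescribed outside a compact set, and in odd dimensions the scattering phase is assumed known.

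All of these results start from a bound on the size of the manifold. It is supplied by Weyl's law, by the Euler characteristic, by the heat invariants relative to a fixed end, or by hypothesis. In dimension three, Canary \cite{Ca} bounds the volume of the convex core by the Euler characteristic and the bottom of the spectrum. No such bound holds in higher dimensions, since the finite covers of a manifold with $\chi=0$ have the same values of both. Nor does the trace formula contain a term that measures the core. The purpose of this paper is to extract the missing bound from the resonances, and so to prove finiteness for hyperbolic metrics with nothing prescribed.

Let $X=\Gamma\backslash\bbH^{n+1}$ be convex co-compact. We always take $X$ to be orientable and of infinite volume. The resolvent $(\Delta_X-s(n-s))^{-1}$ continues meromorphically to $\bbC$ \cite{MM,GZ95}, and the \emph{resonance set} $\calR_X$ consists of its poles, with multiplicity. We write $Z_X$ for the Selberg zeta function.

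\begin{theorem}\label{finite.thm}
Let $n\ge1$. Up to isometry, only finitely many convex co-compact hyperbolic manifolds of dimension $n+1$ have a given resonance set, or a given Selberg zeta function.
\end{theorem}

For $n\ge3$ we know of no earlier bound even on the number of homotopy types. In contrast to \cite{BP}, the theorem concerns constant curvature only.

The size of $X$ will be measured by its \emph{branching volume} $V(X)$. This is the volume in $X$ of the set of points within distance one of the center of an ideal triangle with vertices in the limit set. It is comparable to the volume of the unit neighborhood of the core once the long thin tubes have been discarded. We fix an integer $N$, sufficiently large in terms of $n$, and set
\begin{equation}\label{tZ.def}
\tZ_X(s):=\prod_{j\ge0}Z_X(s+j)^{\binom{N-n+j-1}{j}}.
\end{equation}
This is the Selberg zeta function of $\Gamma\backslash\bbH^{N+1}$. Our main estimate is the following:

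\begin{theorem}\label{decay.thm}
Let $X_k$ be convex co-compact of dimension $n+1$, with $V_k:=V(X_k)\to\infty$. Assume that
\begin{itemize}
\item all closed geodesics have length at least $\ell_0>0$;
\item for each $R$, the number of closed geodesics of length at most $R$ is $o(V_k)$;
\item $\chi(X_k)\ge-o(V_k)$.
\end{itemize}
Then there exist $c>0$ and a nondegenerate interval $I\subset(0,\frac n2)$ such that, along a subsequence,
$$
|\tZ_{X_k}(s)|\le e^{-cV_k}\qquad\text{for all }s\in I.
$$
\end{theorem}

For a closed hyperbolic $3$-manifold, decay of this kind comes from the functional equation $|Z(1-t)|=|Z(1+t)|\,e^{-t^3\vol(X)/3\pi}$. We have no such formula here. Instead we treat $\tZ_X$ as the determinant of the scattering operator, and bound it above by an $L^2$-determinant attached to a random limit set $\Lambda$. The logarithmic derivative of the latter is an off-diagonal entry of the inverse of the Riesz kernel $|x-y|^{-2s}$ on $\Lambda$. This entry vanishes while $\Lambda$ has capacity zero. A percolation argument shows that it has a definite sign just past the value of $s$ at which the capacity becomes positive.

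The limit is taken in the sense of Benjamini and Schramm, as in \cite{ABB}, and the upper semicontinuity of determinants goes back to L\"uck \cite{Lu}. The percolation argument uses the mass transport method of \cite{BLPS} and the capacity criterion of Lyons \cite{Ly}.

The paper is organized as follows. In \S\ref{zeta.sec}--\ref{scatt.sec} we collect what is needed about the zeta function, the convex hull and the scattering operator. Theorem~\ref{finite.thm} is deduced from Theorem~\ref{decay.thm} in \S\ref{finite.sec}. Theorem~\ref{decay.thm} is proved in \S\ref{decay.sec} from two propositions, whose proofs are deferred to \S\ref{dens.sec} and \S\ref{cap.sec}.

\section{Selberg zeta function}\label{zeta.sec}
Each $\gamma\ne1$ in $\Gamma$ is conjugate to a map $x\mapsto e^{\ell(\gamma)}O_\gamma x$ of $\bbR^n$, with $O_\gamma$ orthogonal. Let $\ell_*(\gamma)$ be the length of the underlying primitive geodesic. Summing over conjugacy classes, we set
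\begin{equation}\label{W.def}
W_X(\ell):=\sum_{\ell(\gamma)=\ell}\frac{\ell_*(\gamma)}{\det(1-e^{-\ell}O_\gamma)},\qquad
Z_X(s):=\exp\Bigl(-\sum_\ell \frac{W_X(\ell)}{\ell}e^{-s\ell}\Bigr).
\end{equation}
The abscissa of convergence is the critical exponent $\delta<n$, and $Z_X$ extends meromorphically to $\bbC$ \cite{Fr,PP}. Passing to $\bbH^{N+1}$ divides $W_X(\ell)$ by $(1-e^{-\ell})^{N-n}$, which gives (\ref{tZ.def}). Note that $\tZ_X$ is nondecreasing on $(n,\infty)$, with values in $(0,1]$.

\begin{proposition}\label{data.prop}
The set $\calR_X$ determines $W_X$, and hence $Z_X$. In turn $Z_X$ determines $W_X$, $\delta$, the set of lengths of closed geodesics, an upper bound for the number of closed geodesics of each length, and a lower bound for $\chi(X)$.
\end{proposition}
\begin{proof}
By the trace formula of Guillarmou--Naud \cite[Thm.~1.1]{GN}, the distribution $\sum_{\zeta\in\calR_X}e^{(\zeta-n/2)t}$ on $t>0$ equals a smooth function plus point masses $e^{-n\ell/2}W_X(\ell)$ at the lengths $\ell$. Every term in $W_X(\ell)$ is at least $2^{-n}$ times the shortest length. Finally, by \cite[Thm.~1.9]{PP} and \cite{BO}, the order of $Z_X$ at $s=0$ is $-\chi(X)$ plus a nonnegative spectral multiplicity.
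\end{proof}

\section{Branching volume}\label{hull.sec}
From now on we work in $\bbH^{N+1}$, with isometry group $G$ and base point $o$. The chordal distance on $S^N$, as seen from $o$, is written $|x-y|$, and $\calN(E)$ is the closed unit neighborhood of $E\subset\bbH^{N+1}$. All groups are torsion-free with translation lengths at least $\ell_0$. The notation $A\preceq B$ means $A\le CB$, where $C$ may depend on $n$, $N$, $\ell_0$, on fixed cutoff functions, and on a compact subset of $(0,n+1]$ containing $s$. Other dependence is shown by subscripts.

Let $\calK$ be the space of closed subsets of $S^N$ that have at least three points and lie in some round $n$-sphere, with the Hausdorff topology. For $\Lambda\in\calK$, let $\Ch(\Lambda)$ be the convex hull and $Y(\Lambda)$ the set of centers of ideal triangles with vertices in $\Lambda$. Both depend continuously on $\Lambda$. The \emph{depth} of a point $z$ is $r(z):=\dist(z,Y(\Lambda))$. The sets $\{r(o)\le R\}$ are compact and exhaust $\calK$.

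For a $G$-invariant measure $\nu$ on $\calK$, define
$$
V(\nu):=\nu\{o\in\calN(Y)\},\qquad L(\nu):=\nu\{o\in\calN(\Ch)\}.
$$
By invariance, a different choice of radius changes these by bounded factors. Since $G$ is unimodular, we have the \emph{mass transport principle}: for an invariant measure on configurations $\omega$, and an invariant function $F$ that is nonnegative or integrable,
\begin{equation}\label{mtp}
\iint F(\omega,o,z)\,dz\,d\nu(\omega)=\iint F(\omega,z,o)\,dz\,d\nu(\omega).
\end{equation}

For a convex co-compact group with limit set $\Lambda$, let $V(\Gamma)$ and $L(\Gamma)$ be the volumes of $\Gamma\backslash\calN(Y)$ and $\Gamma\backslash\calN(\Ch)$. The first is comparable to $V(X)$, and we use it in place of $V(X)$. If $\Gamma$ is non-elementary, let $\nu_\Gamma$ be the image of Haar measure on $\Gamma\backslash G$ under $h\mapsto h^{-1}\Lambda$. With Haar measure normalized by hyperbolic volume, $V(\nu_\Gamma)=V(\Gamma)$ and $L(\nu_\Gamma)=L(\Gamma)$.

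\begin{lemma}\label{tube.lem}
\textup{(a)} If $o\in\Ch(\Lambda)$ has large depth $r$, then $\Lambda$ lies in two antipodal balls of radius $O(e^{-r})$.

\textup{(b)} For all $j\ge0$, $\ \nu\{o\in\calN(\Ch),\ j\le r(o)\le j+1\}\preceq V(\nu)$.
\end{lemma}
\begin{proof}
Every point of the hull is within bounded distance of a geodesic with ends in $\Lambda$. A third point of $\Lambda$ gives a point of $Y$ near its projection to that geodesic. This proves (a).

For (b), fix $y\in\calN(Y)$ and consider the points $z\in\calN(\Ch)$ with $r(z)\ge j$ and $\dist(y,z)\le j+2$. Suppose two of them, $z$ and $z'$, are far apart, and let $p$ be the center of the triangle $yzz'$. Either $p$ is near $y$, or the three segments from $p$ to the vertices can be prolonged, up to bounded error, to points of $\Lambda$. In both cases $p$ is near $Y$. Hence $\dist(p,z)\ge j-O(1)$, so $p$ is near $y$, and $z,z'$ subtend a definite angle at $y$. The points $z$ therefore fill a bounded volume. Now apply (\ref{mtp}) to the indicator function of these pairs $(z,y)$.
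\end{proof}

An \emph{$R$-cut} is a partition of $\Lambda$ into two nonempty closed sets whose hulls are at distance greater than $R$. Its \emph{tube} is the common perpendicular of the two hulls.

\begin{lemma}\label{cut.lem}
There is $R_0$ such that, for $R\ge R_0$, every non-elementary convex co-compact $\Gamma$ is the fundamental group of a finite graph of groups with trivial edge groups and convex co-compact vertex groups $\Gamma_v$. The edges are the orbits of $R$-cuts. If $E$ is their number, then:
\begin{enumerate}
\item $E\preceq V(\Gamma)$ and $\sum_vL(\Gamma_v)\preceq_R V(\Gamma)$;
\item the part of $\Gamma\backslash\calN(\Ch)$ with $2R\le r\le R'$ has volume $\preceq R'E$;
\item elements shorter than a quarter of every tube are conjugate into vertex groups;
\item $\chi(\Gamma)\le C\sum_vV(\Gamma_v)-E/3$ when $R=R_0$.
\end{enumerate}
The hulls of distinct conjugates of vertex groups are at distance greater than $R$.
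\end{lemma}
\begin{proof}
The limit set is perfect, so both ends of a tube are near $Y$. A point of the tube at distance $t$ from the nearer end has depth $t+O(1)$. By Lemma~\ref{tube.lem}(a), each point of $\calN(\Ch)$ of depth at least $R/2+O(1)$ is near the tube of an $R$-cut, and two cuts whose tubes pass near a common deep point coincide. With Lemma~\ref{tube.lem}(b), this gives (2) and the bound on $E$.

The perpendicular bisectors of the tubes meet $\Ch(\Lambda)$ in a locally finite family of small disjoint discs. They divide the hull into convex pieces, and the dual graph is a tree. The stabilizer of a cut fixes the midpoint of its tube, so it is trivial. The stabilizer $\Gamma_v$ of a piece acts co-compactly on that piece. Its hull lies on one side of every cut, and so has depth at most $R/2+O(1)$. This gives the last assertion and the rest of (1). An axis that crosses a disc runs along the whole tube. A short translation along it would preserve the cut, which proves (3).

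If $\Gamma_v$ is trivial then its piece is compact. It meets at least three discs, since one disc would give a cut with an empty side and two would give the same cut. There are thus at most $2E/3$ such vertices. Cyclic groups have $\chi=0$, so
\begin{equation}\label{chi.sum}
\chi(\Gamma)=\sum_v\chi(\Gamma_v)-E\le\sum_{\Gamma_v\text{ non-elementary}}\chi(\Gamma_v)-E/3.
\end{equation}
The nerve of a cover of the core by small balls shows that $|\chi(\Gamma_v)|\preceq L(\Gamma_v)$ for nontrivial $\Gamma_v$. Hence $\chi(\Gamma)\preceq V(\Gamma)$ for every non-elementary $\Gamma$. Applying this to each $\Gamma_v$ in (\ref{chi.sum}) gives (4).
\end{proof}

\section{Scattering operator}\label{scatt.sec}
Let $S_s$ be the conformally covariant operator on $S^N$ that becomes $(-\Delta)^{N/2-s}$ under stereographic projection. Its inverse $K_s$ has kernel $c_s|x-y|^{-2s}$, with $c_s>0$ for $0<s<N/2$. In $\re s<N/2$ the family $S_s$ is holomorphic, and the poles of $K_s$ lie in $-\bbN_0$.

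For $\Lambda\in\calK$ and $x\in\Omega:=S^N-\Lambda$, let $\pi(x)$ be the nearest point retraction of $x$ to the hull. Put $d(x,y):=\dist(\pi(x),\pi(y))$ and $r(x):=r(\pi(x))$. In the ball model, define
$$
w(x)^{-N-1}:=\int_{\calN(\Ch)}\Bigl(\frac{1-|z|^2}{|z-x|^2}\Bigr)^{N+1}dz,\qquad g:=w^{-2}|dx|^2 .
$$
The metric $g$ on $\Omega$ is equivariant and continuous in $\Lambda$. We say that $\Lambda$ is \emph{normalized at $x$} if $\pi(x)=o$. In that position $\Lambda$ has diameter $\asymp1$, the point $x$ is at distance $\asymp1$ from it, and $w(y)\asymp\dist(y,\Lambda)$, with all derivatives of $\log w$ bounded near $x$. It follows that $g$ has uniformly bounded geometry. With $D(x,y):=|x-y|^2/(w(x)w(y))$ we also have
\begin{equation}\label{growth}
1+D(x,y)\asymp e^{d(x,y)},\qquad \vol_g\{y:d(x,y)\le R\}\preceq e^{nR}.
\end{equation}
The exponent is $n$ because the hull lies in a copy of $\bbH^{n+1}$.

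On $\Omega$ we set
$$
P:=w^{N-s}S_sw^{-s},\qquad P':=\del_sP,\qquad k(y,x):=c_sD(x,y)^{-s},
$$
so that $Pk(\cdot,x)=\delta_x$. Off the diagonal, the kernel of $P$ is a multiple of $D^{s-N}$. Since $N$ is large, this decays much faster than the volume grows; that is our reason for raising the dimension. In particular $P$ acts on functions with $\norm{u}_*:=\sup_y\norm{u}_{L^2(B_y)}<\infty$, where $B_y$ is a $g$-ball of small fixed radius. Interior elliptic regularity, in the position normalized at $x$, gives
\begin{equation}\label{reg}
\norm{u}_{C^j(B_x)}+|P'u(x)|\preceq_j\norm{Pu}_{C^{j+N}(2B_x)}+\int e^{-(N-s-1)d(x,y)}|u(y)|\,dg(y).
\end{equation}

Call $(\Gamma,\Lambda)$ \emph{admissible} if $\Lambda\in\calK$ and either $\Gamma=1$ or $\Gamma$ is convex co-compact with limit set $\Lambda$. Then $\Sigma:=\Gamma\backslash\Omega$ has bounded geometry. For real $s$, the operator $P$ on $L^2(\Sigma)$ is symmetric, and is the sum of a uniformly elliptic pseudodifferential operator and a bounded one. It is therefore essentially self-adjoint \cite{Ko}. For compact $\Sigma$ it is a multiple of the scattering operator of $\Gamma\backslash\bbH^{N+1}$ at $N-s$. We identify kernels on $\Sigma$ with their lifts to $\Omega\times\Omega$. For a kernel $F(y,x)$ and an operator $A$, we write $[AF](x)$ for $A$ applied in $y$ and evaluated at $y=x$.

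If $w$ is replaced by $\hat w=e^{-a}w$, the corresponding operators are related by
\begin{equation}\label{gauge}
P'=e^{(N-s)a}\bigl(\hat P'-a\hat P-\hat Pa\bigr)e^{-sa}.
\end{equation}
The choice $\hat w(y)=|y-\xi|\,|y-\xi'|/|\xi-\xi'|$ gives the cylinder $\bbR_t\times S^{N-1}$. There $\hat P$ acts on $e^{i\lambda t}$ times a spherical harmonic of degree $l$ by the classical multiplier
\begin{equation}\label{mult}
p_l(s,\lambda)=2^{N-2s}\prod_\pm\frac{\Gamma\bigl(\frac12(l+N-s\pm i\lambda)\bigr)}{\Gamma\bigl(\frac12(l+s\pm i\lambda)\bigr)}.
\end{equation}

The next identity is a form of the known relation between the scattering determinant and the zeta function \cite{PP,Gu}. We include a proof because we need the exact local term.

\begin{lemma}\label{trace.lem}
If $\Sigma$ is compact, then as meromorphic functions of $s$ in $\re s<N/2$,
$$
\int_\Sigma\bigl[P'(P^{-1}-k)\bigr]\,dg=\del_s\log\frac{\tZ(s)}{\tZ(N-s)}.
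$$
\end{lemma}
\begin{proof}
For $n<s\le n+1$, (\ref{growth}) and Schur's test show that $P$ has a bounded inverse with kernel $\sum_\gamma k(y,\gamma x)$. Since $P$ is a holomorphic elliptic family, $P^{-1}$ is meromorphic, and it suffices to treat this range of $s$. Unfolding turns the left side into a sum, over nontrivial conjugacy classes, of the integrals of $[P'k(y,\gamma x)]$ over $\Omega/\ip{\gamma_*}$. Here $\gamma_*$ is the primitive root of $\gamma$.

Use (\ref{gauge}) to pass to the cylinder defined by the fixed points of $\gamma$. The function $a$ is $\gamma_*$-invariant. The term $a\hat P$ contributes nothing, because $Pk(\cdot,\gamma x)=\delta_{\gamma x}$. The same holds for $\hat Pa$, after exchanging the integrations in $x$ and $y$. The exchange is justified since, at distance $R$ from the axis, $a=O(1+R)$ and $k(y,\gamma y)=O(e^{-2sR})$.

What remains is the kernel of $\hat P'\hat P^{-1}$. By (\ref{mult}), the inverse Fourier transform of $\del_s\log p_l$ at $t=\ell>0$ is
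$$
\sum_{j\ge0}\bigl(e^{-(s+l+2j)\ell}+e^{-(N-s+l+2j)\ell}\bigr).
$$
Multiply by the trace of the rotation $O_\gamma\in O(N)$ on harmonics of degree $l$, and sum over $l$. The class of $\gamma$ then contributes
$$
\ell_*(\gamma)\,\frac{e^{-s\ell(\gamma)}+e^{-(N-s)\ell(\gamma)}}{\det(1-e^{-\ell(\gamma)}O_\gamma)},
$$
and these sum to the right side.
\end{proof}

For an orthogonal representation $\theta$ of $\Gamma$, define $\tZ(s,\theta)$ by inserting $\tr\theta(\gamma)$ into the sum (\ref{W.def}) for $\tZ$. By Fried \cite{Fr}, this function is meromorphic of finite order.

\begin{corollary}\label{twist.cor}
The function $\tZ(s,\theta)$ has no poles outside $-\bbN_0$. Its logarithmic derivative is continuous in $(s,\theta)$ wherever $s\notin-\bbN_0$ and $\tZ(s,\theta)\ne0$.
\end{corollary}
\begin{proof}
Only $\re s\le n$ is at issue. The proof of Lemma~\ref{trace.lem} applies unchanged to $P$ acting on the flat bundle defined by $\theta$, and it makes no use of orientation. Off $-\bbN_0$, the left side is singular only where $P$ fails to be invertible. Its residue there is a positive integer, by Gohberg--Sigal \cite{GS}. Where $P$ is invertible, the left side is continuous in $(s,\theta)$.
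\end{proof}

\section{Finiteness of isometry types}\label{finite.sec}
We first dispose of a special deformation. Suppose that a non-elementary convex co-compact representation $\rho^0$ of a group $A$ acts on $\bbH^{m+1}$, with $m\le n$. Each $\theta:A\to O(n-m)$ gives an action $\rho^0\oplus\theta$ on $\bbH^{n+1}$ with the same lengths.

\begin{lemma}\label{hol.lem}
Up to conjugacy, only finitely many $\theta$ give the same function $W$.
\end{lemma}
\begin{proof}
These $\theta$ form a real algebraic set, which has finitely many path components. It suffices to show that the character is constant along a path $\theta_t$. With $\tZ$ formed from $\rho^0$, the product
$$
\prod_{j\ge0}\tZ(s+j,\Sym^j\theta_t)
$$
is determined by $W$, and so is independent of $t$. By Corollary~\ref{twist.cor}, the zeros and poles of each factor lie in a fixed discrete set, and their orders are independent of $t$. The ratio of the values of one factor at two parameters is then entire, of finite order and without zeros. It tends to $1$ as $\re s\to+\infty$, so it equals $1$.

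Now fix $\ell$ and compare the coefficients of $e^{-s\ell}$ for all $j$. We find that
$$
F(x):=\sum_{\ell(\gamma)=\ell}\frac{b_\gamma}{q_\gamma(x)},\qquad q_\gamma(x):=\det(1-x\theta_t(\gamma)),
$$
is independent of $t$, for certain constants $b_\gamma>0$. The tuples $(q_\gamma)$ of complex polynomials of degree at most $n-m$, with $q_\gamma(0)=1$, that give this $F$ form an affine variety. This variety is bounded. Otherwise some of the terms $1/q_\gamma$ would tend to zero off a finite set, along a sequence, while the other $q_\gamma$ converge. That would give $F(0)<\sum b_\gamma$, which is false. A bounded complex affine variety is finite, so each $q_\gamma$ is constant in $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite.thm}]
By Proposition~\ref{data.prop}, we may suppose that the $X_k=\Gamma_k\backslash\bbH^{n+1}$ are pairwise non-isometric with the same $W$ and $Z$. If the groups are cyclic, the zeros of $Z$ on $\re s=0$ and $\re s=-1$ give the length and the rotation angles of a generator. So the groups are non-elementary. If $V(\Gamma_k)$ were unbounded, Proposition~\ref{data.prop} would supply the hypotheses of Theorem~\ref{decay.thm}, and the fixed function $\tZ$ would vanish on an interval. Hence $V(\Gamma_k)$ is bounded.

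The number of orbits of $R_0$-cuts is then bounded. After passing to a subsequence, each tube has bounded length or has length tending to infinity. Apply Lemma~\ref{cut.lem} with $R$ larger than the bounded lengths. We obtain boundedly many vertex groups $\Gamma_{k,v}$, whose cores have bounded diameter. Each is presented by a bounded number of generators, of bounded displacement, with relations of length three, and its orbit map is uniformly quasi-isometric. After conjugating and passing to a further subsequence, we thus have $\Gamma_{k,v}=\rho_k(A_v)$. Here $A_v$ is convex co-compact, and the isomorphisms $\rho_k$ converge to the inclusion.

For each $\gamma\ne1$ in $A_v$, the lengths $\ell(\rho_k(\gamma))$ lie in a fixed discrete set, so they eventually equal $\ell(\gamma)$. In the linear model of $\bbH^{n+1}$, this equality is the polynomial condition $\det(\rho_k(\gamma)-e^{\ell(\gamma)})=0$. By the Hilbert basis theorem, finitely many of these conditions imply all of them. For large $k$, therefore, $\rho_k$ preserves every length.

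Lemma~\ref{cut.lem}(3) shows in the limit that $W=\sum_vW_{A_v}$. Some $A_v$, and hence $\Gamma_{k,v}$, then has the same critical exponent as $\Gamma_k$. A convex co-compact subgroup with a smaller limit set has a strictly smaller exponent \cite[Prop.~2]{DOP}. So $\Gamma_{k,v}$ has the same limit set as $\Gamma_k$, and there are no $R$-cuts. Thus $\Gamma_k=\rho_k(A)$ for a single group $A$, with the same marked lengths for all large $k$.

Marked lengths determine the cross-ratios on the limit set \cite{Ot,Kim}. A bijection between subsets of $S^n$ that preserves cross-ratios is the restriction of a M\"obius map. After conjugation we therefore have $\rho_k=\rho^0\oplus\theta_k$, where $\rho^0$ is the action of $A$ on the smallest totally geodesic subspace containing its hull. This contradicts Lemma~\ref{hol.lem}.
\end{proof}

\section{Decay of the zeta function}\label{decay.sec}
Let $0<s\le n+1$, and write $K=K_s$. For a compact set $E\subset S^N$, let $\calE(E)$ be the Hilbert space of distributions $\sigma$ supported in $E$ with $\norm{\sigma}^2:=\ip{K\sigma,\sigma}<\infty$. This norm is equivalent to that of $H^{s-N/2}$. For $f$ smooth near $\Lambda$, define $\mu_f\in\calE(\Lambda)$ by
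$$
\ip{K\mu_f,\sigma}=\ip{f,\sigma}\qquad\text{for all }\sigma\in\calE(\Lambda),
$$
and put
$$
C_\Lambda(f,f'):=\ip{\mu_f,f'},\qquad \cp_s(\Lambda):=C_\Lambda(1,1).
$$
The form $C_\Lambda$ is symmetric. It is equivariant when $G$ acts on functions by $hf:=|(h^{-1})'|^sf\circ h^{-1}$. By the Adams--Polking theorem \cite[Cor.~3.3.4]{AH}, $\cp_s$ is comparable to the classical Riesz capacity, defined with positive measures and the kernel $|x-y|^{-2s}$. In particular it is subadditive up to a constant, and a ball of radius $\rho$ has capacity $\preceq\rho^{2s}$.

Fix closed balls $B_i\subset\operatorname{int}B_i'$, $i=1,2$, with $B_1'$ and $B_2'$ disjoint. Let $f_i$ be the square of a smooth function that is supported in $\operatorname{int}B_i'$ and equals $1$ near $B_i$. For an invariant measure $\nu$ with $V(\nu)<\infty$, set
$$
M(s):=\int C_\Lambda(f_1,f_2)\,d\nu(\Lambda),\qquad \alpha:=\sup\{s:\nu\{\cp_s>0\}>0\},
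$$
with $\alpha=0$ if there is no such $s$. We have $\alpha\le n/2$. The integral converges absolutely by Lemma~\ref{tube.lem}, since the integrand vanishes unless $o$ is near the hull, and is then $O(e^{-2sr(o)})$.

\begin{proposition}\label{sign.prop}
\textup{(a)} If $L(\nu)<\infty$ and $\cp_\vep(\Lambda)=0$ almost everywhere, where $0<\vep\le1$, then $V(\nu)\le C\vep L(\nu)$, with $C$ depending only on $N$.

\textup{(b)} If $\alpha>0$, then $M(s)=0$ for $s>\alpha$, and $M(s)<0$ for all $s<\alpha$ sufficiently close to $\alpha$.
\end{proposition}

Next we regularize the density in Lemma~\ref{trace.lem}. Let $\psi$ be smooth and even, nonincreasing on $[0,\infty)$, equal to $1$ near $0$ and supported in $(-1,1)$. For an admissible pair and $\eta>0$, put
$$
G_\eta:=\bigl(1-\psi(P/\eta)\bigr)P^{-1},\qquad H_\eta:=k-G_\eta,\qquad t_\eta:=-[P'H_\eta].
$$
Fix a continuous radial bump function $\beta\ge0$ on $\bbH^{N+1}$ with integral one. The \emph{mean} of an equivariant family of functions $t_\Lambda$ on $\Omega$ is
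$$
\tau(t):=\iint_\Omega t_\Lambda(x)\,\beta(\pi(x))\,dg(x)\,d\nu(\Lambda).
$$
It converges when $|t|\preceq e^{-cr}$, by Lemma~\ref{tube.lem}(b).

\begin{proposition}\label{dens.prop}
The following hold for $s$ in a compact subset of $(0,n+1]$ and all sufficiently small $\eta$.

\textup{(a)} For every admissible pair, $|t_\eta(x)|\preceq_\eta e^{-cr(x)}$.

\textup{(b)} Suppose that $\Lambda_j\to\Lambda$ in $\calK$, that $x_j\to x\notin\Lambda$, and that the least displacement of $o$ under $\Gamma_j-\{1\}$ tends to infinity. Then $t_\eta(x_j)$ converges to the value $t_\eta(x)$ for the pair $(1,\Lambda)$.

\textup{(c)} For the pairs $(1,\Lambda)$, the mean $\tau(t_\eta)$ is bounded uniformly in $s$ and $\eta$. As $\eta\to0$ it tends to $-c'_sM(s)$, where $c'_s>0$.
\end{proposition}

We postpone the proofs of these propositions to \S\ref{cap.sec} and \S\ref{dens.sec}, respectively.

\begin{proof}[Proof of Theorem~\ref{decay.thm}]
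Take $V_k=V(\Gamma_k)$. Along a subsequence, $V_k^{-1}\nu_{\Gamma_k}$ converges vaguely on $\calK$ to an invariant measure $\nu$ with $1\le V(\nu)<\infty$.

We claim that $\alpha>0$. Suppose not, and apply Lemma~\ref{cut.lem} with $R=R_0$. The measures $\nu_k':=V_k^{-1}\sum_v\nu_{\Gamma_{k,v}}$, summed over the non-elementary vertex groups, have bounded $L$. Let $\nu'$ be a vague limit, so that $L(\nu')<\infty$. Couple $\nu'_k$ with $V_k^{-1}\nu_{\Gamma_k}$ by recording the limit set of $\Gamma_k$ along with that of the vertex group. At most one conjugate of a vertex group has its hull within distance one of $o$. On that event the second marginal is dominated by $V_k^{-1}\nu_{\Gamma_k}$. Taking the limit of the couplings, we see that $\nu'$-almost every set lies in a set whose capacities all vanish. Proposition~\ref{sign.prop}(a) gives $\nu'=0$, and so $\sum_vV(\Gamma_{k,v})=o(V_k)$.

Lemma~\ref{cut.lem}(4) and the hypothesis on $\chi$ now give $E_k=o(V_k)$. By Lemma~\ref{cut.lem}(2), the depth on the hull is bounded $\nu$-almost everywhere. Hence $L(\nu)<\infty$, and Proposition~\ref{sign.prop}(a) gives $V(\nu)=0$. This contradiction proves the claim.

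Let $\lambda_j(s)$ be the eigenvalues of $P$ on $\Sigma_k$, and set
$$
\Psi(s):=\sum_j\int_{|\lambda_j(s)|}^\infty\psi(u/\eta)\,\frac{du}u\ \ge0,\qquad
\Xi(s):=\log\frac{|\tZ_{X_k}(s)|}{\tZ_{X_k}(N-s)}+\Psi(s).
$$
Where $P$ is invertible, $\Psi'=-\tr\bigl(P'\psi(P/\eta)P^{-1}\bigr)$, and Lemma~\ref{trace.lem} gives $\Xi'=\int_{\Sigma_k}t_\eta\,dg$. Near a point $s_0$ where $P$ is not invertible, the product of the small eigenvalues is analytic in $s$. So $\Xi$ is a continuous function plus a multiple of $\log|s-s_0|$, and the multiple is zero because $\Xi'$ is bounded.

At $s=n+1$ the norm of $P^{-1}$ is bounded independently of $k$, by Schur's test. For small $\eta$ we thus have $\Psi(n+1)=0$, and so $\Xi(n+1)\le0$. Since $\Psi\ge0$ and $\tZ_{X_k}(N-s)\le1$, we conclude that
\begin{equation}\label{upper}
\log|\tZ_{X_k}(s_1)|\le-\int_{s_1}^{n+1}\int_{\Sigma_k}t_\eta\,dg\,ds,\qquad \alpha/2\le s_1\le n+1.
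\end{equation}

The inner integral equals the integral over $h\in\Gamma_k\backslash G$ of $\int t_\eta\,\beta(\pi(x))\,dg$, formed for the pair $(h^{-1}\Gamma_kh,h^{-1}\Lambda_k)$. The part where $r(o)>R$ is $O_\eta(e^{-cR}V_k)$, by Proposition~\ref{dens.prop}(a) and Lemma~\ref{tube.lem}(b). The part where a nontrivial element moves $o$ by at most $R'$ is $o(V_k)$, since it lies within bounded distance of the closed geodesics of length at most $R'$. On the rest we use Proposition~\ref{dens.prop}(b). Thus
$$
V_k^{-1}\int_{\Sigma_k}t_\eta\,dg\to\tau(t_\eta),
$$
boundedly in $s$.

By Proposition~\ref{sign.prop}(b), there are $\vep,c>0$ such that $-\int_{s_1}^{n+1}c_s'M(s)\,ds\ge3c$ for all $s_1\in I:=[\alpha-2\vep,\alpha-\vep]$. By Proposition~\ref{dens.prop}(c), we can fix $\eta$ so that $\int_{s_1}^{n+1}\tau(t_\eta)\,ds\ge2c$ on $I$. For large $k$, the right side of (\ref{upper}) is then at most $-cV_k$ on $I$.
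\end{proof}

\section{Density estimates}\label{dens.sec}
This section proves Proposition~\ref{dens.prop}. The order of $P$ exceeds $N/2$, so $(P+i)^{-1}\delta_x$ is uniformly bounded in $L^2(\Sigma)$. It follows that $u:=H_\eta(\cdot,x)$ satisfies
\begin{equation}\label{u.eq}
\norm{u}_*\preceq_\eta1,\qquad Pu=\psi(P/\eta)(\cdot,x)-\sum_{\gamma\ne1}\delta_{\gamma x}.
\end{equation}
The kernel of $\psi(P/\eta)$ is bounded with all derivatives, uniformly for $\eta\le1$. By (\ref{reg}), $t_\eta$ and $H_\eta(x,x)$ are bounded.

\subsection{Decay along tubes}
Let $r=r(x)$ be large, and put $U_x:=\{y:d(x,y)\le r/2\}$. By Lemma~\ref{tube.lem}(a), volume grows linearly within $U_x$. We claim that for any $v$ with $Pv$ smooth on $U_x$,
\begin{equation}\label{tube.est}
|v(x)|\preceq e^{-cr}\bigl(\norm{v}_*+\norm{Pv}_{C^{3N}(U_x)}\bigr)+\int_{U_x}k(x,y)\,|Pv(y)|\,dg(y).
\end{equation}
Take a cutoff $\varphi$ that passes from $1$ to $0$ where $d(x,\cdot)=r/4+O(1)$. Then $v(x)=\int k(x,y)P(\varphi v)(y)\,dg(y)$. The term $\varphi Pv$ gives the integral in (\ref{tube.est}). By (\ref{growth}) and (\ref{reg}), $[P,\varphi]v(y)$ is bounded by the two norms in (\ref{tube.est}) times $e^{-(N-s-n)|d(x,y)-r/4|}$. Its integral against $k$ gives the first term.

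Apply (\ref{tube.est}) to the $L^2(\Sigma)$-valued function $\Phi(y):=1_{[-\eta,\eta]}(P)\delta_y$. It satisfies $\norm{P\Phi(y)}\le\eta\norm{\Phi(y)}$. For small $\eta$ and $c'$, the integral term can be absorbed in the norm $\sup_y\min(e^{c'r(y)},R)\norm{\Phi(y)}$, uniformly in $R$. Thus $\norm{\Phi(x)}\preceq e^{-c'r(x)}$, and the same bound holds for $\psi(P/\eta)(\cdot,x)$ and its derivatives.

For $\gamma\ne1$ we have $d(x,\gamma x)\ge r-O(1)$, since otherwise $\gamma$ would preserve a cut. We can therefore apply (\ref{tube.est}) and (\ref{u.eq}) to $u$ at every point within distance $r/8$ of $x$. With (\ref{reg}) this gives
\begin{equation}\label{H.decay}
|H_\eta(x,x)|+|t_\eta(x)|\preceq_\eta e^{-cr(x)},
\end{equation}
which proves (a).

\subsection{Convergence}
In the setting of (b), the metrics converge smoothly on compact subsets of $\Omega$. For $z\notin\bbR$, the lifts of $(P_j-z)^{-1}\delta_{x_j}$ are bounded in $\norm{\cdot}_*$. Any local weak limit lies in $L^2(\Omega)$, because every compact set eventually embeds in $\Sigma_j$. It solves $(P-z)v=\delta_x$, because the tails of the kernels of $P_j$ are uniformly integrable. By essential self-adjointness it equals $(P-z)^{-1}\delta_x$.

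The functions of $\lambda$ defining $G_\eta$ and $\psi(P/\eta)$ are limits of linear combinations of resolvents in the norm $\sup(1+|\lambda|)\,|\cdot|$. Their kernels therefore converge weakly as well. By (\ref{reg}) and (\ref{u.eq}), $H_\eta(\cdot,x_j)$ converges smoothly near $x$, and (b) follows.

\subsection{Removing the regularization}
Now let $\Gamma=1$. Then $P\ge0$, since its quadratic form is that of $S_s$ restricted to $C_0^\infty(\Omega)$. In the energy space of $S_s$, the orthogonal complement of $C_0^\infty(\Omega)$ is $K\calE(\Lambda)$. The variational formula
$$
\ip{\varphi,P^{-1}\varphi}=\sup_{v\in C_0^\infty(\Omega)}\bigl(2\ip{\varphi,v}-\ip{v,Pv}\bigr)
$$
then shows that $P$ is injective and that, as forms on test functions, $P^{-1}=k-H$, where
$$
H(y,x):=C_\Lambda(e_x,e_y),\qquad e_x(\xi):=c_sw(x)^s|x-\xi|^{-2s}.
$$

Hence $E_\eta:=H_\eta-H$ is the kernel of $\psi(P/\eta)P^{-1}$. It is positive semidefinite and decreases to $0$ as a form. Since $H$ is positive semidefinite too, $E_\eta(x,x)\le H_{\eta_0}(x,x)\preceq e^{-cr(x)}$ for $\eta\le\eta_0$. By the Cauchy--Schwarz inequality, both $E_\eta(\cdot,x)$ and the derivatives of $PE_\eta(\cdot,x)=\psi(P/\eta)(\cdot,x)$ are $O(E_\eta(x,x)^{1/2})$. So (\ref{reg}) shows that the kernels $E_\eta$ are equicontinuous, that they tend to $0$ pointwise, and that
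$$
|t_\eta+[P'H]|=|[P'E_\eta]|\preceq E_\eta(x,x)^{1/2}.
$$
Thus $\tau(t_\eta)$ is uniformly bounded and tends to $-\tau([P'H])$.

\subsection{Computation of the mean}
To finish the proof of (c), we must show that $\tau([P'H])=c_s'M(s)$.

A distribution of finite energy supported on an $n$-sphere has fewer than $n/2$ normal derivatives. Its coefficients lie in Sobolev spaces on that sphere of order at least $-n/2$. There is therefore an integer $m$, depending on $n$ but \emph{not on $N$}, with two properties. First, $C_\Lambda$ is a distribution of order at most $m$ in the variables $(\xi,\xi')$, supported on $\Lambda\times\Lambda$. Second, when $o\in\Ch(\Lambda)$,
\begin{equation}\label{order}
\norm{\mu_f}\preceq\cp_s(\Lambda)^{1/2}\norm{f}_{C^m}.
\end{equation}

We have $H(y,x)=\ip{C_\Lambda,F}$ with $F:=e_x(\xi)e_y(\xi')$. Fix $\xi\ne\xi'$ and use (\ref{gauge}) to pass to their cylinder. There $F$ becomes $c_s^2|\xi-\xi'|^{-2s}e^{s(t(x)-t(y))}$. By (\ref{mult}), the function $s'\mapsto p_0(s',is)$ vanishes at $s'=s$ with positive derivative. Since $[PF]=0$, we obtain
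\begin{equation}\label{split}
[P'F]\,dg=c\,\Theta_x(\xi,\xi')\,dx-\bigl[P\bigl((a(y)-a(x))F\bigr)\bigr]\,dg,
\end{equation}
with $c>0$, where
$$
\Theta_x:=\frac{|\xi-\xi'|^{N-2s}}{|x-\xi|^N|x-\xi'|^N},\qquad
a(y)-a(x)=\log\frac{w(y)\,|x-\xi|\,|x-\xi'|}{w(x)\,|y-\xi|\,|y-\xi'|}.
$$
We may pair (\ref{split}) with $C_\Lambda$, and do so under the integrals in $y$. Indeed, after $m$ derivatives in $(\xi,\xi')$ the singularities in $y$ have order at most $2s+m+1<N$. So the contribution of a shrinking neighborhood of $\Lambda$ tends to zero in $C^m$.

The last term of (\ref{split}) gives $[PJ]$, where $J(y,x):=\ip{C_\Lambda,(a(y)-a(x))F}$. This kernel is smooth, equivariant and \emph{antisymmetric}. In the position normalized at $x$, (\ref{order}) and Lemma~\ref{tube.lem}(a) bound $J$ and its $y$-derivatives by a multiple of $e^{m'd(x,y)-sr(x)}$, with $m'$ depending only on $n$. For large $N$ we may therefore apply (\ref{mtp}). Since $P$ is symmetric, this shows that $\tau([PJ])$ is unchanged when the arguments of $J$ are exchanged. (Near the diagonal, cut $J$ off to bounded range and continue analytically in the order of $P$ from the range where its kernel is locally integrable.) Hence $\tau([PJ])=0$.

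For the first term, fix $x_0\notin B_1'\cup B_2'$. The group $G$ is transitive on distinct triples, so for some $c''>0$ and all test functions $\varphi$,
$$
\int\varphi(x)\,\Theta_x\,dx=c''\int_G\varphi(hx_0)\,(hf_1\otimes hf_2)\,dh .
$$
The integral over each fiber $\{hx_0=x\}$ converges in $C^m$ away from $x$. To see this, put $x=x_0=\infty$. The similarities of ratio $\rho$ then contribute $\rho^{N-2s}F_0((\xi-\xi')/\rho)\,d\rho/\rho$, where $F_0$ is smooth with compact support away from $0$. The mean of the first term is thus a positive multiple of
$$
\iint_G\beta(\pi_\Lambda(hx_0))\,C_\Lambda(hf_1,hf_2)\,dh\,d\nu(\Lambda).
$$
The substitution $\Lambda\mapsto h\Lambda$ turns this into $M(s)$, because $\beta$ has integral one and $x_0\notin\Lambda$ almost everywhere. This completes the proof of Proposition~\ref{dens.prop}. \qed

\section{Capacity estimates}\label{cap.sec}
It remains to prove Proposition~\ref{sign.prop}. We first show that $C_\Lambda(f_1,f_2)$ is essentially negative when $\Lambda$ has small capacity. We then use percolation to show that large capacity is rare when $s$ is close to $\alpha$.

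\subsection{Sets of small capacity}
Write $\cp=\cp_s$, and set
$$
a:=\cp(\Lambda\cap B_1'),\quad b:=\cp(\Lambda\cap B_2'),\quad a_0:=\cp(\Lambda\cap B_1),\quad b_0:=\cp(\Lambda\cap B_2).
$$

\begin{lemma}\label{small.lem}
There is $c>0$ with the following property. For each $\vep>0$ there is $\kappa_0>0$ such that
$$
C_\Lambda(f_1,f_2)\le-c\,a_0b_0+\vep\,ab\qquad\text{whenever }\kappa:=\cp(\Lambda)\le\kappa_0.
$$
The constants are locally uniform in $s$.
\end{lemma}
\begin{proof}
Let $|\sigma|$ be the norm in $H^{-q}$ for a large fixed $q$. For $\sigma\in\calE(E)$ we have $|\ip{\varphi\sigma,1}|\le\cp(E)^{1/2}\norm{\varphi\sigma}$. The commutator $[\varphi,K]$ has order one lower than $K$. By interpolation there is thus $\vartheta\in(0,1]$ such that
\begin{equation}\label{weak}
|\sigma|\preceq\cp(E)^{1/2}\norm{\sigma},\qquad |\ip{[\varphi,K]\sigma,\sigma'}|\preceq\cp(E)^\vartheta\norm{\sigma}\norm{\sigma'}.
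\end{equation}
Also $|\ip{K\sigma,\sigma'}|\preceq|\sigma|\,|\sigma'|$ when the supports are separated. We write $\varphi\prec\varphi'$ if $\varphi'=1$ near $\supp\varphi$.

By symmetry we may assume $b\le a$. Let $\mu:=\mu_{f_1}$, so that $\norm{\mu}\preceq a^{1/2}$. Suppose that $\varphi\prec\varphi'$ are supported in the interior of a closed set $E$ disjoint from $\supp f_1$, and put $\kappa':=\cp(\Lambda\cap E)$. Then $\ip{K\mu,\varphi^2\mu}=0$, so $\norm{\varphi\mu}^2=\ip{[K,\varphi]\mu,\varphi\mu}$. Splitting $\mu=\varphi'\mu+(1-\varphi')\mu$ gives $\norm{\varphi\mu}\preceq\kappa'^\vartheta\norm{\varphi'\mu}+\kappa'^{1/2}|\mu|$. After finitely many iterations,
\begin{equation}\label{local}
\norm{\varphi\mu}\preceq\kappa'a^{1/2}+\kappa'^{1/2}|\mu|.
\end{equation}

Choose $f_1\prec\varphi_1\prec\varphi_2$ supported in $\operatorname{int}B_1'$, and let $\mu':=(1-\varphi_1)\mu$. We have $|\varphi_1\mu|\preceq a$. The identity $\ip{K\mu,(1-\varphi_2)\mu}=0$ gives
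$$
\norm{(1-\varphi_2)\mu}\preceq\kappa^{1/2}a+\norm{(\varphi_2-\varphi_1)\mu},
$$
and (\ref{local}) bounds the last term by $a^{3/2}+a^{1/2}|\mu|$. Hence $|\mu'|\preceq\kappa(a+|\mu|)$. For small $\kappa$ we conclude that
\begin{equation}\label{mu.est}
|\mu|\preceq a,\qquad|\mu'|\preceq\kappa a,\qquad\norm{\varphi\mu}\preceq b^{1/2}a\quad\text{if }\supp\varphi\subset\operatorname{int}B_2'.
\end{equation}

Let $\omega_i$ be the equilibrium distribution of $\Lambda\cap B_i'$, that is, $\mu_1$ for this set. Then
$$
C_\Lambda(f_1,f_2)=\ip{f_2\mu',K\omega_2}=\ip{K\mu',f_2\omega_2}+\ip{\mu',[f_2,K]\omega_2}.
$$
Split the last term with a cutoff $\varphi\succ f_2$ supported in $\operatorname{int}B_2'$. By (\ref{weak}) and (\ref{mu.est}), it is $O(\kappa^\vartheta ab)$. Since $\ip{K\mu,f_2\omega_2}=0$, the first term equals $-\ip{\varphi_1\mu,U}$, where $U:=K(f_2\omega_2)$. All derivatives of $U$ are $O(b)$ on $B_1'$. Commuting once more, we get
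$$
\ip{\varphi_1\mu,U}=\ip{\varphi_1U\mu,K\omega_1}=\ip{f_1\omega_1,U}+O(\kappa^\vartheta ab).
$$
Therefore
\begin{equation}\label{two.body}
C_\Lambda(f_1,f_2)=-\ip{K(f_1\omega_1),f_2\omega_2}+O(\kappa^\vartheta ab).
\end{equation}

For real $\varphi$ supported in $B_1'$, (\ref{weak}) gives $\ip{\omega_1,\varphi^2}=\norm{\varphi\omega_1}^2+O_\varphi(a^{1+\vartheta})$. Take in particular $\varphi^2=f_1$, and let $\omega_0$ be the equilibrium distribution of $\Lambda\cap B_1$. Then
$$
\norm{\varphi\omega_1}^2\ge2\ip{K\varphi\omega_1,\omega_0}-\norm{\omega_0}^2=a_0+O(a^{1+\vartheta}).
$$
The distributions $f_1\omega_1/a$ are bounded in $H^{-q}$. We have just shown that, as $\kappa\to0$, each of their limit points is a positive measure of mass at least $\lim a_0/a$. The same holds for $f_2\omega_2/b$. The kernel of $K$ is smooth and positive on $B_1'\times B_2'$, so the lemma follows from (\ref{two.body}) by compactness.
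\end{proof}

\subsection{Hyperplane percolation}
Let $\Pi_s$ be the invariant Poisson process of hyperplanes in $\bbH^{N+1}$, normalized so that a segment of length $t$ meets $2st$ hyperplanes on average. It divides space into convex \emph{cells}. Let $\Vis_s$ be the ideal boundary of the cell containing $o$. Visibility in models of this kind was studied in \cite{BJST}.

\begin{lemma}\label{vis.lem}
For compact $E\subset S^N$, $\ \mathbb P(\Vis_s\cap E\ne\emptyset)\asymp\cp_s(E)$, locally uniformly in $s$.
\end{lemma}
\begin{proof}
A segment of length $t$ is uncut with probability $e^{-2st}$. The segments from $o$ toward $\xi$ and $\xi'$ are both uncut with probability $\preceq e^{-4st}|\xi-\xi'|^{-2s}$. The lower bound follows by the second moment method.

For the upper bound, note that each hyperplane hides a spherical cap from $o$. Say that it has level $j$ if its distance from $o$ lies in $[j\log2,(j+1)\log2)$. Partition $S^N$ into nested dyadic cubes, those of level $j$ having size a small multiple of $2^{-j}$. Give each cube of level $j$ its own independent copy of the level $j$ process, acting only on that cube. By Harris's inequality, applied one level at a time, this increases the probability that some point of $E$ is not hidden.

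For each cube, single out a family of hyperplanes of its level that hide all of it, with a fixed expected number $-\log p>0$. Let $\mathcal T$ be the tree of cubes $Q$ that meet $E$ and are not wholly hidden by any one of the \emph{other} hyperplanes attached to $Q$ or its ancestors. If a point of $E$ is not hidden, then independent percolation on $\mathcal T$ with parameter $p$ has an infinite ray from the root. By Lyons's theorem \cite{Ly}, this has conditional probability at most twice the effective conductance of $\mathcal T$, where level $j$ carries conductances $\asymp p^j$. That is at most a constant times
$$
\sum_j\sum_{Q\in\mathcal T\text{ of level }j}p^j\varphi(Q)^2,
$$
for any $\varphi\ge0$ whose sum along every ray of cubes meeting $E$ is at least $1$.

The hyperplanes of level at most $j$ that hide all of a cube $Q$ of level $j$ have expected number $2sj\log2-O(1)$. Hence $p^j\,\mathbb P(Q\in\mathcal T)\preceq2^{-2sj}$. Take expectations and minimize over $\varphi$. The result is the capacity of the tree of cubes meeting $E$, with conductances $2^{-2sj}$. This is $\preceq\cp_s(E)$, by the comparison of dyadic and Riesz energies \cite{BeP}.
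\end{proof}

\begin{proof}[Proof of Proposition~\ref{sign.prop}\textup{(a)}]
By Lemma~\ref{vis.lem}, each closed cell $\calP$ of $\Pi_\vep$ almost surely meets $\Ch(\Lambda)$ in a bounded set. We claim that
\begin{equation}\label{isop}
\vol\calN(Y\cap\calP)\le C\vol\calN(\del\calP\cap\Ch).
\end{equation}
Let $z_1,\dots,z_m$ be a maximal $1$-separated subset of $\del\calP\cap\Ch$. It suffices to cover $Y\cap\calP$ by $O(m)$ balls of bounded radius.

Let $\xi_i$ be the endpoint of the ray from $z_1$ through $z_i$, and measure distances on the sphere from $z_1$. The three rays from a point $z\in Y\cap\calP$ to the vertices of its triangle leave $\calP$ near three of the $z_i$. Unless $z$ is near one of the $z_i$, two of these three directions make a definite angle with the direction of $z_1$. Then $z$ is near the point at distance $\log(1/|\xi_i-\xi_j|)$ along the ray toward $\xi_i$, for some $i,j$.

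Order the distinct $\xi_i$ so that each is as far as possible from its predecessors, and call this distance $\rho_i$. For $t=|\xi_i-\xi_j|$, the first point together with those having $\rho_l\ge t/3$ forms a $t/3$-net. It contains distinct points within $t/3$ of $\xi_i$ and of $\xi_j$, and the later of the two has $t/3\le\rho_l\le5t/3$. So $z$ is near the point at distance $\log(1/\rho_l)$ along the ray toward $\xi_l$. This proves (\ref{isop}).

Apply (\ref{mtp}) to the pairs $(\Lambda,\calP)$, spreading the volume of $\calN(Y\cap\calP)$ evenly over $\calN(\del\calP\cap\Ch)$. If $J$ hyperplanes meet the unit ball about $o$, then at most $2^J$ cells do. Thus
$$
V(\nu)\le C\,L(\nu)\,\mathbb E\bigl[2^J1_{J\ge1}\bigr]\le C'\vep L(\nu).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sign.prop}\textup{(b)}]
For $s>\alpha$ we have $\calE(\Lambda)=0$ almost everywhere, by (\ref{weak}), so $M(s)=0$. Now let $s<\alpha$ be close to $\alpha$, and put
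$$
Q:=\int a_0b_0\,d\nu,
$$
which is finite by Lemma~\ref{tube.lem}. If $E,E'$ are disjoint closed sets, then $E\times E'$ is covered by finitely many $G$-translates of $B_1\times B_2$. Invariance and subadditivity give
\begin{equation}\label{pairs}
\int\cp(\Lambda\cap E)\cp(\Lambda\cap E')\,d\nu\preceq_{E,E'}Q.
\end{equation}
A set of positive capacity has two disjoint closed subsets of positive capacity, so $Q>0$.

Define an invariant measure $\nu'$ on $\calK$ by intersecting $\Lambda$ with the ideal boundaries of the cells of $\Pi_s$, and summing over the cells for which the intersection has at least three points. We estimate $\nu'$ in three ways.

First, $L(\nu')\preceq Q$. Delete the $J$ hyperplanes that meet the unit ball about $o$. The at most $2^J$ cells meeting that ball merge into the cell of $o$. If one of them contributes to $L(\nu')$, then the new visible set meets both $\Lambda\cap E$ and $\Lambda\cap E'$, for one of finitely many fixed pairs of disjoint closed sets. Delete also the hyperplanes whose caps meet both $E$ and $E'$; their expected number is finite. The two events are now independent. The deletions amount to conditioning on an event of probability $\succeq1$, so Lemma~\ref{vis.lem} and (\ref{pairs}) give the bound.

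Second, let $\vep:=2(\alpha-s)$. The union of $\Pi_s$ and an independent $\Pi_\vep$ is $\Pi_{s+\vep}$, and $s+\vep>\alpha$. The two halves of Lemma~\ref{vis.lem} then show that $\cp_\vep=0$ holds $\nu'$-almost everywhere. By part (a),
$$
V(\nu')\preceq(\alpha-s)\,Q.
$$

Third, suppose that $\cp(\Lambda)>\kappa_0$. Small balls have small capacity, so among a fixed finite family of balls there are three, mutually disjoint, each meeting $\Lambda$ in a set of capacity $\succeq_{\kappa_0}1$. By Lemma~\ref{vis.lem} and Harris's inequality, $\Vis_s$ meets all three sets with probability $\succeq_{\kappa_0}1$. In that case $o$ has bounded depth for $\Lambda\cap\Vis_s$. Hence
\begin{equation}\label{rare}
\nu\{\cp(\Lambda)>\kappa_0\}\preceq_{\kappa_0}V(\nu')\preceq(\alpha-s)\,Q.
\end{equation}

By (\ref{pairs}) we have $\int ab\,d\nu\preceq Q$. Choose the error constant in Lemma~\ref{small.lem} so that the error term integrates to at most $cQ/2$. This fixes $\kappa_0$, independently of $s$. On the set in (\ref{rare}), both $C_\Lambda(f_1,f_2)$ and $a_0b_0$ are bounded. Therefore
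$$
M(s)\le\bigl(-c/2+C(\alpha-s)\bigr)Q,
$$
which is negative for $s$ close to $\alpha$.
\end{proof}

\end{document}
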